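\documentclass[11pt]{amsart}
\usepackage[a4paper,text={147mm,230mm},centering]{geometry}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\Bbbk}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
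\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Fuk}{\mathrm{Fuk}}
\newcommand{\MF}{\mathrm{MF}}
\newcommand{\Cl}{\mathrm{Cl}}

\begin{document}
\title[Gelfand-Cetlin fibers and mirror symmetry]{Gelfand-Cetlin fibers and homological mirror symmetry for Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study compositions of Lagrangian correspondences which are fiber bundles rather than embeddings, and apply them to Gelfand-Cetlin systems. We prove that the monotone Fukaya category of every partial flag manifold of type A, over any algebraically closed field, is split-generated by explicit Gelfand-Cetlin fibers. These fibers are found by the Euclidean algorithm and need not be tori. As a consequence, homological mirror symmetry holds between $\Gr(k,\C^n)$ and Rietsch's Landau-Ginzburg model for all $k$ and $n$.
\end{abstract}

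\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Strominger-Yau-Zaslow picture \cite{SYZ} tells us where to look for generators of the Fukaya category of a Fano manifold. Each critical point of the mirror potential should come from a fiber of a Lagrangian fibration, equipped with a local system. For a toric Fano manifold, one torus fiber accounts for all critical points and does generate \cite{EL}.

For flag manifolds, one torus is not enough. The potential of the torus fiber of the Gelfand-Cetlin system \cite{GS,NNU} describes only an open chart of Rietsch's mirror \cite{Ri08,MR}, and critical points may lie outside it. For $\Gr(2,\C^4)$ two of the six do, and Nohara-Ueda \cite{NU} matched them with a fiber diffeomorphic to $\U(2)$. The non-torus fibers were classified in \cite{CKO,ChK} and proposed there as candidates for the missing objects.

Hong-Kim-Lau \cite{HKL} recovered the mirror of $\Gr(2,\C^n)$ by gluing deformation spaces of tori and of immersed Lagrangians. They deduced homological mirror symmetry for $\mathrm{OG}(1,\C^5)$, and for $\Gr(2,\C^4)$ under a generation assumption (see also \cite{Sm} for quadrics). Using tori, homological mirror symmetry was later proved for $\Gr(k,\C^n)$ with $n$ prime by Castronovo \cite{Cas}, and for $\Gr(2,\C^n)$ with $n$ odd by Castronovo-Gorsky-Simental-Speyer \cite{CGSS}. The missing critical points have recently been revisited in \cite{YY,CK}. For general $k$ and $n$, to our knowledge, it was not known that every critical point corresponds to a non-zero object.

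This paper has two parts. We first prove a Floer theoretical result on non-embedded compositions. We then use it to find generators for all flag manifolds of type A, and to prove homological mirror symmetry for all Grassmannians.

\subsection{Fibered compositions}
A Lagrangian Gelfand-Cetlin fiber is an iterated composition of Lagrangian correspondences, each of which is an orbit of a unitary group. Evans-Lekili \cite{EL} proved a generation theorem for \emph{free} Lagrangian orbits. Our orbits are not free, and the stabilizer appears as the fiber of a composition which fails to be embedded. The following theorem deals with this failure.

\begin{thmx}[Theorem \ref{thm:fibered}]
Suppose that a sequence of monotone Lagrangian correspondences composes cleanly to a fiber bundle over an embedded monotone Lagrangian $B$. Assume that the fiber is a compact connected Lie group and that the bundle satisfies the Leray-Hirsch condition. Then the sequence has the Floer theory of an iterated cone of copies of $B$.
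\end{thmx}

\subsection{Fukaya categories of flag manifolds}
Let $X$ be a monotone partial flag manifold of $\C^n$, viewed as a conjugacy class of Hermitian matrices, with eigenbundles $E_1,\dots,E_r$ in decreasing order of eigenvalues. Let $e$ be a local idempotent of $QH(X)$. Evaluating the Chern polynomial of $\C^n/E_1$ at the corresponding point of $\operatorname{Spec}QH(X)$ gives a polynomial $A_e(x)$. For each $m\le n$, apply the Euclidean algorithm to $x^m$ and the remainder of $A_e$ modulo $x^m$. Let $m_1,m_2,\dots$ be the degrees of the successive quotients. We define $L_e\subset X$ by requiring, for every $m$, that the upper-left $m\times m$ block have the eigenvalues
\begin{equation}\label{eq:spectrum}
\lambda_a=\sum_{b>a}m_b-\sum_{b<a}m_b\quad\text{with multiplicities } m_a .
\end{equation}

\begin{thmx}[Theorem \ref{thm:generation}]\label{thmB}
Work over any algebraically closed field, with any non-zero values of the quantum parameters. For every $e$, the Gelfand-Cetlin fiber $L_e$ is a monotone Lagrangian. With a suitable rank one local system, it split-generates the summand $e\,D^\pi\Fuk(X)$. No other monotone Gelfand-Cetlin fiber gives a non-zero object of this summand.
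\end{thmx}

In particular each $L_e$ is non-displaceable. We do not assume that $QH(X)$ is semisimple. The proof is an induction through smaller flag manifolds, and it meets non-semisimple rings even when $X$ is a Grassmannian.

\begin{thmx}[Theorem \ref{thm:hms}]\label{thmC}
Let $(\check X,W)$ be Rietsch's mirror of $X=\Gr(k,\C^n)$, where $0<k<n$ are arbitrary. For every $\lambda\in\C$,
\[
D^\pi\Fuk(X)_\lambda\;\simeq\;\MF^\pi(\check X,W-\lambda).
\]
The same holds for any partial flag manifold of type A and any $\lambda$ such that the critical points in $W^{-1}(\lambda)$ are non-degenerate.
\end{thmx}

\begin{example}
For $\Gr(2,\C^4)$, the two points with $c_1=0$ have $A_e=x^2+c$ with $c\ne0$. The degrees of the quotients for $m=3,2,1$ are $(1,1,1)$, $(2)$, $(1)$. The prescribed spectra are $(2,0,-2)$, $(0,0)$, $(0)$, so $L_e$ is the fiber $\U(2)$. The other four points give the monotone torus.
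\end{example}

\begin{remark}
One would like to have Theorem \ref{thmC} for all $G/P$ and all $\lambda$, and we do not prove this. At a degenerate critical point in type A we obtain a generator, but we do not identify its $A_\infty$-algebra with a matrix factorization algebra. We do not treat other Lie types. Also, unlike \cite{HKL}, we do not construct the variety $\check X$ by gluing.
\end{remark}

\subsection*{Notations}
The coefficient field $\kk$ is algebraically closed, and categories are $\Z/2$-graded. We write $Z^-$ for $(Z,-\omega)$ and $\Delta_Z\subset Z^-\times Z$ for the diagonal. The symbol $\langle N\rangle$ denotes the split-closed triangulated subcategory generated by $N$. A superscript $\pi$ denotes idempotent completion.

\section{Monotone Floer theory and the moment correspondence}

We recall the Floer theory that we use and state the results quoted from the literature.

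\subsection{Branes and correspondences}
All closed symplectic manifolds below are products of flag manifolds and their conjugates, normalized by $[\omega]=c_1$. Each such $Z$ carries a \emph{twisting class} $q\in H^2(Z;\kk^\times)$, which specifies the values of the quantum parameters. A \emph{brane} is a closed, oriented, spin, monotone Lagrangian with a trivialization of $q$ on it and a rank one local system. For correspondences we use relative spin structures in the usual way. The twist multiplies the sign of each rigid curve by a weight, which depends only on its relative class and is multiplicative under gluing. It therefore has no effect on the constructions quoted below.

Let $\Fuk(Z)$ be the monotone Fukaya category \cite{Sh}. Each brane $L$ has a potential $w(L)\in\kk$, and the closed-open map sends $c_1$ to $w(L)\cdot 1_L$. Morphisms are defined between branes of equal potential, and $\Fuk(Z)_\lambda$ consists of those of potential $\lambda$. The ring $QH(Z)=HF(\Delta_Z,\Delta_Z)$ is a product of local rings. Each local idempotent $e$ cuts out a summand $e\,D^\pi\Fuk(Z)$, in which the potential is the value of $c_1$ at $e$ \cite[\S4]{EL}. We write $eN$ for the component of an object $N$.

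A \emph{generalized brane} is a sequence $\PP=(P_{01},\dots,P_{l-1,l})$ of compact correspondences, with brane structures, leading from a point to $Z$. These are the objects of the extended category $\Fuk^\#(Z)$. A correspondence induces an $A_\infty$-functor by concatenation, and an embedded composition may replace two adjacent terms \cite{MWW,WW,LL}. We use this theory in the form of \cite[\S5]{EL}, which allows the cotangent bundle of a compact group as an intermediate manifold.

For a brane $V\subset Z_1$, let $\Phi_V\colon\Fuk^\#(Z_1\times Z_2)\to\Fuk^\#(Z_2)$ be the functor of the correspondence $V\times\Delta_{Z_2}$. If $w(V_1)=w(V)$, then
\begin{equation}\label{eq:kunneth}
\Phi_V(V_1\times V_2)\cong HF(V,V_1)\otimes V_2 ,
\end{equation}
compatibly with endomorphisms of $V_1$ and $V_2$. Indeed, a basis of $HF(V,V_1)$ tensored with $1_{V_2}$ defines a morphism from right to left. With product perturbation data, it is a quasi-isomorphism by the K\"unneth formula.

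The next lemma is the standard argument of resolving the diagonal \cite{AS,EL}.

\begin{lemma}\label{lem:diagonal}
Let $L_0,L_1\subset X$ be branes of equal potential with $e\Delta_X\in\langle L_0^-\times L_1\rangle$. Then $e\,HF(L_1,L_1)\ne0$, and $eL_1$ split-generates $e\,D^\pi\Fuk(X)$.
\end{lemma}

\begin{proof}
Since $e\Delta_X\neq0$, it has a non-zero morphism to $L_0^-\times L_1$. Thus $e\,HF(L_0,L_1)\neq0$, and this is a unital module over $e\,HF(L_1,L_1)$. Let $N$ be a brane with $eN\ne0$. The functor $\Phi_{N^-}$ sends $e\Delta_X$ to $eN$. By \eqref{eq:kunneth}, it sends $L_0^-\times L_1$ to a sum of shifts of $L_1$. Hence $eN\in\langle eL_1\rangle$.
\end{proof}

\subsection{Loops in the unitary group}\label{sec:loops}
Let $K=\U(m)$. For a line $\ell\subset\C^m$, consider the loop which rotates $\ell$ once and fixes $\ell^\perp$. We orient it so that the bundle it clutches over $\bP^1$ has degree one. Letting $\ell$ vary in $\bP^j$ gives a class $a_j\in H_{2j}(\Omega K)$. By Bott \cite{Bott},
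\[
H_*(\Omega K;\kk)=\kk[a_0^{\pm1},a_1,\dots,a_{m-1}],
\]
and the coproduct of $a_j$ is $\sum_i a_i\otimes a_{j-i}$.

Suppose that $K$ acts on $Y$ in a Hamiltonian way. Counting holomorphic sections in families of Hamiltonian fibrations over $\bP^1$ gives Savelyev's ring homomorphism $S_Y\colon H_*(\Omega K)\to QH(Y)$ \cite{Sav}. Set
\[
A_Y(x)=\sum_{j<m}S_Y(a_j)\,x^j\in QH(Y)[x]/(x^m).
\]
The weights of section classes depend on an equivariant lift of $q$, so $A_Y$ is defined up to a factor in $\kk^\times$. Restricting the action to $\U(m-1)$ reduces $A_Y$ modulo $x^{m-1}$. For the diagonal action on a product,
\begin{equation}\label{eq:product}
A_{Y'\times Y}=A_{Y'}\cdot A_Y .
\end{equation}
To see this, apply the ring homomorphism $S$ for the group $K\times K$ to the coproduct.

We normalize the moment map $\mu$ by $[\omega+\mu]=c_1^K(Y)$. The \emph{moment correspondence} from $T^*K$ to $Y^-\times Y$ is
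\[
M=\{(g,\mu(y),y,gy) : g\in K,\ y\in Y\}.
\]
The normalization says that action and winding number agree along a circle subgroup at a fixed point. Hence $M$ forms monotone tuples with exact Lagrangians in $T^*K$ and monotone Lagrangians in $Y^-\times Y$. The twisting class is trivial on $M\cong K\times Y$, since it is trivial on $\{1\}\times Y$ and $H_2(K)=0$. Let $0_K\subset T^*K$ be the zero section.

We quote two results.
\begin{itemize}
\item (Evans-Lekili \cite[\S\S3, 5, 6]{EL}.) The correspondence $M$ defines an $A_\infty$-functor from the wrapped category of $T^*K$ to $\Fuk^\#(Y^-\times Y)$, which sends the cotangent fiber to $\Delta_Y$. The image $(0_K,M)$ of the zero section is a Koszul twisted complex built from $\Delta_Y$. Its edges are the images of generators of the augmentation ideal of $H_*(\Omega K)$. If the edges are nilpotent in $e\,QH(Y)$, then $e\Delta_Y\in\langle(0_K,M)\rangle$.
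\item (Chow \cite[Theorem 1.5]{Chow}.) The map $H_*(\Omega K)\to QH(Y)$ induced by this functor is $S_Y$. The identity holds with coefficients recording the section classes, hence for every twist.
\end{itemize}
Neither statement requires a free action. In \cite{EL}, freeness is used afterwards to replace $(0_K,M)$ by an embedded Lagrangian.

\begin{proposition}\label{prop:EL}
Suppose that the value of $A_Y$ at a local idempotent $e$ is a constant polynomial. Then $e\Delta_Y\in\langle(0_K,M)\rangle$ for a suitable local system on $M$.
\end{proposition}

\begin{proof}
A local system on $M$ pulled back from $K$ rescales all $S_Y(a_j)$ by an arbitrary common factor. So we may assume that the value is $1$. Then the augmentation ideal $(a_0-1,a_1,\dots,a_{m-1})$ acts nilpotently on $e\,QH(Y)$, and the two results above apply.
\end{proof}

\section{Fibered compositions}

Let $\PP=(P_{01},\dots,P_{l-1,l})$ be a generalized brane in $Z$ of potential zero. Its \emph{fiber product} is
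\[
P=\{(z_1,\dots,z_l): (z_{i-1},z_i)\in P_{i-1,i}\text{ for all } i\},
\]
where $z_0$ is the point. Let $\pi\colon P\to Z$ be the last projection.

\begin{definition}\label{def:fibers}
Let $B\subset Z$ be a connected monotone Lagrangian which admits a brane structure. We say that $\PP$ \emph{fibers over} $B$ if the following hold.
\begin{enumerate}
\item $P$ is cut out cleanly.
\item $\pi$ is a fiber bundle over $B$, with fibers $P_z$ diffeomorphic to a compact connected Lie group.
\item There are homogeneous classes $v_1,\dots,v_s\in H^*(P;\kk)$ which restrict to a basis of each $H^*(P_z;\kk)$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:fibered}
Suppose that $\PP$ fibers over $B$. Let $N$ be a brane of potential zero with $HF(N,\PP)\ne0$. Then $B$ has a brane structure of potential zero with the following property. Over the full subcategory with objects $B$ and $N$, the module $\cP=CF(-,\PP)$ is an iterated cone of $s$ shifted copies of $\cY=CF(-,B)$.
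\end{theorem}

When the fiber is a point this is a geometric composition theorem, and the use of a low energy argument follows \cite{LL,Fu}. We first compute the terms of area zero, and then correct the classes $v_i$ one at a time.

\subsection{The area filtration}
Move $N$ by a Hamiltonian isotopy so that it is transverse to $B$, and fix any brane structure on $B$. The four complexes
\[
CF(B,B),\qquad CF(B,\PP),\qquad CF(N,B),\qquad CF(N,\PP)
\]
come from the clean intersections $B$, $P$, $N\cap B$ and $\coprod_{z\in N\cap B}P_z$. Choose Floer data of size $\varepsilon$ which restrict to Morse functions on these. The generators are then short chords near the critical points. Choose the perturbation data for operations with at most $s+2$ inputs to be of size $O(\varepsilon)$ as well. For a curve $u$ counted by such an operation, let $a(u)$ be its symplectic area after the short chords are contracted to points.

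\begin{lemma}\label{lem:filtration}
For small $\varepsilon$, the four complexes have real gradings such that every operation among them with $d\le s+2$ inputs is a finite sum
\[
\mu^d=\sum_{a\ge0}\mu^d_a,\qquad \deg\mu^d_a=2-d-2a,
\]
where $\mu^d_a$ counts curves of area $a$. The first two complexes are graded by the Morse index, and only integers $a$ occur in operations not involving $N$.
\end{lemma}

\begin{proof}
By monotonicity, the index of a curve is $2a(u)$ plus a sum of contributions from its ends. This defines a real degree for each generator, such that a rigid curve has degree $2-d-2a(u)$. The degree of a generator is its Morse index plus a constant attached to the component of the intersection. Since $B$ and $P$ are connected, we may take this constant to be zero for the first two complexes. Comparing with the $\Z/2$-grading shows that $a(u)\in\Z$ when $N$ is not involved.

In general $a(u)$ lies in a discrete subset of $\R$ which is independent of $\varepsilon$, because $N\cap B$ is finite. The energy of $u$ is non-negative and equals $a(u)+O(\varepsilon)$. Hence $a(u)\geq0$ for small $\varepsilon$.
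\end{proof}

The operations $\mu^d_0$ satisfy the $A_\infty$-relations by themselves. We write $\overline H$ for cohomology with respect to $\mu^1_0$.

\begin{lemma}\label{lem:local}
There is a rank one local system $\rho$ on $P$ such that
\begin{align*}
\overline H\,CF(B,B)&=H^*(B), & \overline H\,CF(B,\PP)&=H^*(P;\rho),\\
\overline H\,CF(N,B)&=\bigoplus_{z\in N\cap B}\kk\, z, & \overline H\,CF(N,\PP)&=\bigoplus_{z\in N\cap B}H^*(P_z;\rho).
\end{align*}
Up to signs and non-zero scalars, the products of $v\in H^*(P;\rho)$ with $b\in H^*(B)$ and with $z$ are $v\cup\pi^*b$ and $v|_{P_z}$.
\end{lemma}

\begin{proof}
A curve of area zero has energy $O(\varepsilon)$, so it stays near the intersection loci. These groups are therefore local Floer cohomologies of clean intersections. They can be computed in the Morse-Bott model, where curves of area zero are constant. The additive statements are Po\'zniak's theorem \cite{Poz,Sch}. The system $\rho$ combines the orientation system with the brane data.

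For the products we check that constant quilted triangles are regular. Write $P$ as the intersection of $\prod P_{i-1,i}$ with $C\times Z$, where $C$ is the product of the diagonals of the intermediate manifolds. At a point of $P_z$, let $V_0,V_1,V_2$ be the tangent spaces of $\prod P_{i-1,i}$, $C\times B$ and $C\times N$. Since $\pi$ is a submersion onto $B$,
\[
V_1=(V_1\cap V_0)+(V_1\cap V_2).
\]
Such a triple is a direct sum of triples of real lines in $\C$, in each of which the middle line equals one of the other two. For these summands the constant triangle is regular. The kernel of the linearized operator consists of constants for any conformal structures on the patches, and the index does not depend on these structures. So the constant quilt is regular too. The same argument applies with $B$ in place of $N$.

The two moduli spaces are thus $P$ and $P_z$. Their evaluation maps are the identity, the projection $\pi$ and the inclusion $P_z\subset P$, which gives the stated products.
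\end{proof}

We will use the following fact twice.
\begin{equation}\label{eq:acyclic}
\text{If $\partial=\textstyle\sum_{a\geq 0}\partial_a$ is a differential as above and $\partial_0$ is acyclic, then $\partial$ is acyclic.}
\end{equation}
Indeed, let $h$ be a contraction for $\partial_0$ of degree $-1$. Then $\partial h+h\partial$ is the identity plus terms of negative degree. It is invertible because the complex is finite dimensional.

\subsection{Construction of the cones}

\begin{proof}[Proof of Theorem \ref{thm:fibered}]
A non-trivial rank one local system on a connected Lie group has no cohomology. So if $\rho$ were non-trivial on the fibers, Lemma \ref{lem:local} and \eqref{eq:acyclic} would give $HF(N,\PP)=0$. Hence $\rho$ is pulled back from $B$. After changing the local system on $B$, we may assume that $\rho$ is trivial.

The complex $CF(B,\PP)$ now contains a non-zero $\mu^1_0$-cocycle $v$ of degree zero, and it vanishes in negative degrees. Therefore $\mu^1v=0$. Since $\mu^1\mu^1=\pm w(B)\cdot\mathrm{id}$, we get $w(B)=0$.

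Order the $v_i$ so that their degrees $d_i$ are non-decreasing. By the Leray-Hirsch theorem they form a basis of $H^*(P)$ over $H^*(B)$. We construct modules $\cP_0=\cP,\cP_1,\dots,\cP_s$ such that $\cP_i$ is the cone of a morphism $\cY[-d_i]\to\cP_{i-1}$ and the following hold.
\begin{enumerate}
\item[(a)] The complexes $\cP_i(B)$, $\cP_i(N)$ and the operations with at most $s+2-i$ inputs decompose by area as in Lemma \ref{lem:filtration}.
\item[(b)] Compatibly with products,
\[
\overline H\cP_i(B)=H^*(P)\Big/\sum_{j\le i}H^*(B)\,v_j,\qquad
\overline H\cP_i(N)=\bigoplus_z H^*(P_z)\Big/\sum_{j\le i}\kk\,v_j|_{P_z}.
\]
\end{enumerate}
For $i=0$ these are Lemmas \ref{lem:filtration} and \ref{lem:local}.

Suppose that $\cP_{i-1}$ has been constructed, and let $\partial=\sum_{a\in\Z_{\geq0}}\partial_a$ be the differential of $\cP_{i-1}(B)$. Represent $v_i$ by a $\partial_0$-cocycle $v_{i,0}$. We solve successively
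\[
\partial_0v_{i,a}=-\sum_{b=1}^a\partial_b\,v_{i,a-b},\qquad \deg v_{i,a}=d_i-2a .
\]
The right-hand side is a $\partial_0$-cocycle of degree $d_i+1-2a<d_i$. It is exact, because by (b) the group $\overline H\cP_{i-1}(B)$ vanishes in degrees below $d_i$. The finite sum $\tilde v_i=\sum_a v_{i,a}$ is then a cocycle.

By the Yoneda construction \cite[(1g)]{Sei}, $\tilde v_i$ defines a morphism $\cY[-d_i]\to\cP_{i-1}$, whose components are the operations with $\tilde v_i$ inserted as the module input. Let $\cP_i$ be its cone. Assigning area $a$ to $v_{i,a}$ gives (a). On $\overline H$, the morphism sends $b$ to $v_i\cup\pi^*b$ and sends $z$ to $v_i|_{P_z}$. Both maps are injective by (b) for $i-1$. The long exact sequences of the cone now give (b) for $i$.

Finally $\overline H\cP_s(B)=\overline H\cP_s(N)=0$. By \eqref{eq:acyclic} the module $\cP_s$ is acyclic, which proves the theorem.
\end{proof}

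\section{Review of flag manifolds}\label{sec:flags}

This section describes the points of $\operatorname{Spec}QH(X)$ by polynomials. The results are type A forms of Peterson's theory, see \cite{Ri03,Chow2}. We include proofs of the statements in the form that we need.

\subsection{Quantum cohomology and the Euclidean algorithm}
Let $\mm=(m_1,\dots,m_r)$ be a sequence of positive integers with sum $m$. Let $X_\mm$ be the set of Hermitian $m\times m$ matrices with spectrum \eqref{eq:spectrum}, and let $E_1,\dots,E_r$ be the eigenbundles. We choose signs so that $E_1\subset E_1\oplus E_2\subset\cdots$ is a holomorphic flag and the inclusion is the moment map of $\U(m)$. Summing the weights of $TX_\mm=\bigoplus_{a<b}\operatorname{Hom}(E_a,E_b)$ shows that this moment map is normalized as in Section \ref{sec:loops}. Note that $-X_\mm=X_{\bar\mm}$, where $\bar\mm$ is the reversed sequence. The case $r=1$ is a point.

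For monic polynomials $Q_1,\dots,Q_r$ of degrees $m_1,\dots,m_r$ and scalars $p_1,\dots,p_{r-1}$, define
\begin{equation}\label{eq:euclid}
D_{r+1}=1,\qquad D_r=Q_r,\qquad D_a=Q_aD_{a+1}-p_aD_{a+2}.
\end{equation}

\begin{theorem}[Astashkevich-Sadov, Kim, Ciocan-Fontanine; see \cite{CF}]\label{thm:QH}
Put $p_a=\pm q_a$, with signs depending only on $\mm$. The ring $QH(X_\mm)$ is generated by the coefficients of $Q_1,\dots,Q_r$, subject to the relation $D_1=x^m$. In this presentation,
\[
D_2=\sum_j c_{m-m_1-j}(\C^m/E_1)\,x^j .
\]
\end{theorem}

For a local idempotent $e$, let $A_e\in\kk[x]$ be the value of $D_2$ at $e$. For a unit $A$ of $\kk[x]/(x^m)$, represent $A$ by a polynomial of degree less than $m$. Let $\tau_m(A)$ be the sequence of degrees of the quotients in the Euclidean algorithm for $x^m$ and $A$.

\begin{lemma}\label{lem:euclid}
\begin{enumerate}
\item For any local idempotent $e$ of $QH(X_\mm)$, the polynomial $A_e$ is a unit modulo $x^m$ and $\tau_m(A_e)=\mm$.
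\item Every unit $A$ is a scalar multiple of $A_e$, for some twisting class on $X_{\tau_m(A)}$ and some $e$.
\item The sequence $\tau_m(A^{-1})$ is the reverse of $\tau_m(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
When all $p_a$ are non-zero, \eqref{eq:euclid} is the Euclidean algorithm for the coprime pair $(D_1,D_2)$, with the remainders made monic. So (1) and (2) follow from Theorem \ref{thm:QH}.

For (3), put $p_r=1$ and consider the product of the matrices $\left(\begin{smallmatrix}Q_a&-p_a\\1&0\end{smallmatrix}\right)$ for $a=1,\dots,r$. Its first column is $(D_1,D_2)$. Its upper right entry is $-\tilde D$, where $\tilde D$ is the polynomial $D_1$ formed from $Q_1,\dots,Q_{r-1}$. Taking determinants gives $D_2\tilde D\equiv\prod p_a$ modulo $x^m$. Since $D_1$ is a tridiagonal determinant, it does not change when the data are reversed. Hence $(D_1,\tilde D)$ is the pair $(D_1,D_2)$ of the reversed data.
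\end{proof}

\subsection{The action of loops}

\begin{proposition}\label{prop:seidel}
For $X=X_\mm$ with its $\U(m)$-action, $A_X=\kappa D_2$ for some $\kappa\in\kk^\times$.
\end{proposition}

\begin{proof}
Let $\cE_\ell\cong\cO(1)\oplus\cO^{m-1}$ be the sheaf of $\C^m$-valued functions on $\bP^1$ which may have a simple pole at $0$ with residue in $\ell$. The pairing of $S_X(a_j)$ with a Schubert class counts pairs $(\ell,\sigma)$. Here $\ell\in\bP^j$, and $\sigma$ is a section of the flag bundle of $\cE_\ell$ with $\sigma(\infty)$ in the Schubert variety.

The vertical tangent bundle is a quotient of the pullback of $\operatorname{End}\cE_\ell$, whose summands have degree at least $-1$. So all stable sections are unobstructed. By Kleiman's theorem, for a general translate of the Schubert variety the solutions of expected dimension zero are finite, transverse, and have smooth domain.

Fix a vector $v$ spanning $\ell$. Consider the rotations of $\bP^1$ about $0$ and $\infty$, and the automorphisms
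\[
w\mapsto w+z^{-1}\varphi(w)\,v\qquad(\varphi\in(\C^m)^*,\ \varphi(v)=0)
\]
of $\cE_\ell$. They generate a connected group which acts trivially on the fiber at $\infty$, so they fix every solution. Invariance under rotations forces $\sigma$ to be a constant flag away from $0$. Invariance under the automorphisms then forces its first subspace to contain $\ell$.

Thus only one section class contributes, namely the one in which all subbundles have degree one. Let $\kappa$ be its weight. Its moduli space is $\{(\ell,\xi)\in\bP^j\times X:\ell\subset E_1(\xi)\}$, the zero set of a transverse section of $\cO(1)\otimes\C^m/E_1$. The pushforward of the Euler class to $X$ is $c_{m-m_1-j}(\C^m/E_1)$.
\end{proof}

\section{Generation by Gelfand-Cetlin fibers}

\subsection{One step of the Gelfand-Cetlin system}
Write $\xi^{(m)}$ for the upper-left $m\times m$ block of a matrix $\xi$. A \emph{Gelfand-Cetlin fiber} is a subset of a flag manifold obtained by prescribing the spectra of all $\xi^{(m)}$.

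Let $X$ and $X'$ be flag manifolds of $\C^n$ and $\C^{n-1}$ as in Section \ref{sec:flags}. The group $K=\U(n-1)$ acts on $Y=X'\times X$ with normalized moment map $\mu(\xi',\xi)=\xi'+\xi^{(n-1)}$. We identify $\Lambda=\mu^{-1}(0)$ with its image in $X$. For $\xi\in\Lambda$, write
\[
\xi=\begin{pmatrix}\eta&v\\ v^*&c\end{pmatrix},\qquad \eta=-\xi'.
\]
For $t\in\R$, let $E_t(\eta)$ and $E_t(\xi)$ be the $t$-eigenspaces. Let $v_t$ be the component of $v$ in $E_t(\eta)$, and put $F_t=E_t(\eta)\cap v^\perp$.

\begin{lemma}\label{lem:orbit}
Suppose that $\Lambda$ is not empty.
\begin{enumerate}
\item $\Lambda$ is a single $K$-orbit. The map $\Lambda\to X'$ is a fiber product of the sphere bundles of some of the $E_t(\eta)$.
\item The elements of $K$ taking $\xi_0$ to $\xi_1$ correspond to the tuples of isometries $F_t(\xi_0)\to F_t(\xi_1)$.
\item Over $\Lambda$, each of $E_t(\eta)$ and $E_t(\xi)$ is either $F_t$ or the sum of $F_t$ and a trivial line bundle.
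\end{enumerate}
\end{lemma}

\begin{proof}
We have
\[
\det(x-\xi)=\det(x-\eta)\Big(x-c-\sum_t\frac{|v_t|^2}{x-t}\Big).
\]
So for $\eta\in-X'$, the condition $\xi\in X$ amounts to fixing $c$ and all $|v_t|$. The stabilizer $\prod_t\U(E_t(\eta))$ of $\eta$ acts transitively on such vectors $v$, which proves (1). The spaces $F_t$ and the non-zero vectors $v_t$ give an orthogonal decomposition of $\C^{n-1}$. This proves (2), and (3) for $E_t(\eta)$.

Let $\epsilon_n$ be the last basis vector. Then $F_t=E_t(\xi)\cap\epsilon_n^\perp$. The projection of $\epsilon_n$ to $E_t(\xi)$ has $K$-invariant length, so it vanishes everywhere or nowhere on $\Lambda$. This proves (3) for $E_t(\xi)$.
\end{proof}

Call a closed Lagrangian in a flag manifold \emph{good} if it is connected and monotone, and if its tangent bundle and all eigenbundles are stably trivial over it. A good Lagrangian is spin. Every twisting class is trivial on it, since the second cohomology of the flag manifold is generated by the first Chern classes of the eigenbundles.

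Let $L'\subset X'$ be a good brane. Define
\begin{equation}\label{eq:LP}
L=\{\xi\in X:-\xi^{(n-1)}\in L'\},\qquad \PP=\Phi_{L'^-\times L'}(0_K,M).
\end{equation}
Then $\PP$ is a generalized brane of potential zero in $X^-\times X$. Its fiber product is
\[
P=\{(g,\xi_0,\xi_1)\in K\times L\times L: g\xi_0g^{-1}=\xi_1\}.
\]

\begin{proposition}\label{prop:step}
One of the following holds.
\begin{enumerate}
\item $HF(\Delta_X,\PP)=0$.
\item $L$ is a good Lagrangian, and $\PP$ fibers over $L\times L$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $\Lambda$ is empty then (1) holds. Otherwise $\Lambda$ is an orbit in the zero level of $\mu$, so it is isotropic in $Y$. As $L$ is the preimage of $L'$ under $\Lambda\to X'$, it is isotropic in $X$ and has dimension $\dim\Lambda-\dim_\C X'$.

If $\Lambda$ is not Lagrangian, then $\dim L<\dim_\C X$. A generic Hamiltonian perturbation of $\Delta_X$ then misses $L\times L$. The Floer complex with $\PP$ has no generators, and (1) holds.

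Suppose that $\Lambda$ is Lagrangian. Then so is $L$. By Lemma \ref{lem:orbit}, $L$ is connected, and the bundles $F_t$, $E_t(\xi)$ and $TL$ are stably trivial over $L$.

We check monotonicity. The classes $[\omega+\mu]$ and $c_1^K(Y)$ have canonical lifts to $H^2_K(Y,\Lambda;\R)$, the second being half of the Maslov class. The lifts agree because $H^1_K(\Lambda;\R)=0$, so $\Lambda$ is monotone. Given a disk $u$ in $(X,L)$, the image of its boundary in $L'$ bounds a disk $u'$ in $X'$. Then $(u',u)$ is a disk in $(Y,\Lambda)$. Its area and Maslov index are the sums of those of $u'$ and $u$, as for any embedded composition. Since $\Lambda$ and $L'$ are monotone, so is $L$. Thus $L$ is good.

It remains to verify Definition \ref{def:fibers}. Along $\Lambda$ we have $\ker d\mu=(T\Lambda)^\omega=T\Lambda$. So the fiber product $K\times\Lambda$ of $(0_K,M)$ is clean. The map $K\times\Lambda\to X'\times X'$ is a submersion, and $P$ is the preimage of $L'\times L'$. Hence $P$ is clean.

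By Lemma \ref{lem:orbit}(2), $P\to L\times L$ is the fiber product of the bundles of isometries between the two pullbacks of $F_t$. Its fiber is a product of unitary groups. Let $f$ be the rank of $F_t$. Since $F_t$ is stably trivial, its bundle of isometries embeds fiberwise in a trivial bundle $L\times L\times\U(f+j)$, by the standard inclusion on each fiber. The restriction $H^*(\U(f+j))\to H^*(\U(f))$ is surjective. This provides the classes in Definition \ref{def:fibers}(3).
\end{proof}

\subsection{The generation theorem}
For a local idempotent $e$ of $QH(X)$, the fiber defined in the introduction is
\[
L_e=\{\xi\in X:\ \xi^{(m)}\in X_{\tau_m(A_e)}\text{ for } 1\le m\le n\}.
\]
The condition for $m=n$ holds automatically, by Lemma \ref{lem:euclid}(1).

\begin{theorem}\label{thm:generation}
Let $X$ be a flag manifold of $\C^n$ with any twisting class, and let $e$ be a local idempotent of $QH(X)$. Then $L_e$ is a good Lagrangian. It has a brane structure such that $e\,HF(L_e,L_e)\ne0$ and $eL_e$ split-generates $e\,D^\pi\Fuk(X)$. No brane on another Gelfand-Cetlin fiber has a non-zero component in this summand.
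\end{theorem}

\begin{proof}
We argue by induction on $n$. For $n=1$, $X$ is a point. Let $n>1$.

By Lemma \ref{lem:euclid}(2), there are a flag manifold $X'$ of $\C^{n-1}$, a twisting class on it, and a local idempotent $e'$ such that
\begin{equation}\label{eq:choice}
A_{e'}A_e\equiv\text{const}\pmod{x^{n-1}}.
\end{equation}
By induction $L'=L_{e'}$ is a good brane with $e'HF(L',L')\ne0$. Form $L$ and $\PP$ as in \eqref{eq:LP}. By Lemma \ref{lem:euclid}(3), we have $-X_{\tau_m(A_{e'})}=X_{\tau_m(A_e)}$ for all $m\le n-1$. Hence $L=L_e$.

By Proposition \ref{prop:seidel}, \eqref{eq:product} and \eqref{eq:choice}, the value of $A_Y$ at $e'\otimes e$ is constant. Proposition \ref{prop:EL} gives
\[
(e'\otimes e)\Delta_Y\in\langle(0_K,M)\rangle .
\]
Apply the functor $\Phi_{L'^-\times L'}$. By \eqref{eq:kunneth}, the left side becomes $e'HF(L',L')\otimes e\Delta_X$. The first factor is non-zero, so
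\begin{equation}\label{eq:delta}
e\Delta_X\in\langle\PP\rangle .
\end{equation}
In particular $HF(\Delta_X,\PP)\neq0$. By Proposition \ref{prop:step}, $L$ is good and $\PP$ fibers over $B=L\times L$.

Now apply Theorem \ref{thm:fibered} with $N=\Delta_X$. Over the subcategory with objects $B$ and $\Delta_X$, the module of $\PP$ lies in $\langle\cY\rangle$. By \eqref{eq:delta}, so does the module of $e\Delta_X$. The Yoneda lemma gives $e\Delta_X\in\langle B\rangle$. A rank one local system on $L\times L$ is an external product. So $B=L_0^-\times L_1$ for two branes on $L$, which have equal potential since $w(B)=0$. By Lemma \ref{lem:diagonal}, the brane $L_1$ has the required properties.

Finally, a brane with a non-zero component in the summand has non-zero Floer cohomology with $L_1$, so it meets $L_e$. Distinct fibers are disjoint, which proves the last claim.
\end{proof}

\section{Homological mirror symmetry for $\Gr(k,\C^n)$}

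From now on $\kk=\C$, unless stated otherwise. Let $d=\dim_\C X$, and let $\Cl_d$ be the complex Clifford algebra on $d$ odd generators.

\subsection{Semisimple summands}

\begin{proposition}\label{prop:clifford}
If $e\,QH(X)=\C$, then $e\,D^\pi\Fuk(X)\simeq\operatorname{Perf}(\Cl_d)$.
\end{proposition}

\begin{proof}
Let $L$ be the generator from Theorem \ref{thm:generation}. Put $R=e\,HF(L,L)$ and $B=L^-\times L$. Then $\operatorname{Hom}^*(B,e\Delta_X)=R\neq0$, as a module over $\operatorname{End}^*(B)=HF(L,L)^{\mathrm{op}}\otimes HF(L,L)$.

By Poincar\'e duality in Floer cohomology, some composition $e\Delta_X\to B[i]\to e\Delta_X$ is non-zero. It is invertible because $\operatorname{End}^*(e\Delta_X)=\C$. So $e\Delta_X$ is a direct summand of $B[i]$. It follows that $R$ is a projective $R$-bimodule whose endomorphism ring is $\C$. In other words, $R$ is a separable $\Z/2$-graded algebra with graded center $\C$.

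Such an algebra is Morita equivalent to $\Cl_0$ or to $\Cl_1$. In the first case all graded traces on it are even, and in the second case they are odd. Poincar\'e duality on $L$ gives a non-zero graded trace on $R$ of parity $d$. Hence $R$ is Morita equivalent to $\Cl_d$. A separable algebra has no Hochschild cohomology in positive length, so the $A_\infty$-algebra of $eL$ is formal. As $eL$ split-generates, the proposition follows.
\end{proof}

Rietsch's mirror of $X$ is a smooth affine variety $\check X$ of dimension $d$ with a regular function $W$. Its Jacobian ring is isomorphic to $QH(X)$, and the isomorphism sends $W$ to $c_1(X)$. See \cite{Ri08,MR} for Grassmannians and \cite{LRYZ} for all partial flag manifolds of type A.

\begin{theorem}\label{thm:hms}
Let $X$ be a partial flag manifold of type A. Suppose that all critical points in $W^{-1}(\lambda)$ are non-degenerate. Then
\[
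D^\pi\Fuk(X)_\lambda\simeq\MF^\pi(\check X,W-\lambda).
\]
For $X=\Gr(k,\C^n)$ the hypothesis holds for every $\lambda$.
\end{theorem}

\begin{proof}
The critical points in $W^{-1}(\lambda)$ correspond to the local idempotents at which $c_1$ takes the value $\lambda$. The corresponding local rings are equal to $\C$. By Proposition \ref{prop:clifford}, the left side is a direct sum of copies of $\operatorname{Perf}(\Cl_d)$, one for each of these points.

The right side is the direct sum of the matrix factorization categories of the completed local rings at the same points \cite{Or}. By the Morse lemma and \cite{Dy}, each of these is $\operatorname{Perf}(\Cl_d)$.

For a Grassmannian, Theorem \ref{thm:QH} identifies $\operatorname{Spec}QH(X)$ with the scheme of factorizations $Q_1Q_2=x^n\pm q$. This scheme is reduced, because $x^n\pm q$ has simple roots.
\end{proof}

\subsection{The generators}
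Take $q=1$. The idempotents of $QH(\Gr(k,\C^n))$ are indexed by the sets $I$ of $k$ distinct roots of $\zeta^n=(-1)^{k+1}$, through $Q_1=\prod_{\zeta\in I}(x-\zeta)$. Write $s_{i\times j}$ for the Schur polynomial of the rectangle with $i$ rows and $j$ columns.

\begin{corollary}\label{cor:schur}
Let $L_I$ be the fiber whose $m$-th spectrum is \eqref{eq:spectrum}, where the partial sums $m_1+\dots+m_a$ are the integers $1\le i\le m$ with $s_{i\times(m-i)}(I)\neq0$. The $L_I$ are exactly the monotone Lagrangian Gelfand-Cetlin fibers of $\Gr(k,\C^n)$ which have non-zero Floer cohomology for some rank one local system.
\end{corollary}

\begin{proof}
Modulo $x^n$, the polynomial $A_I=Q_2$ is proportional to $1/Q_1$. Hence it is proportional to $\sum_jh_jx^j$, where $h_j$ is the complete symmetric polynomial in the complex conjugate set $\bar I$. The partial sums of $\tau_m(A_I)$ are the degrees of the denominators of the convergents of $\sum_{j<m}h_jx^{j-m}$. By the classical theory of continued fractions, these are the $i$ for which the Hankel determinant $\det(h_{m+1-a-b})_{1\le a,b\le i}$ is non-zero. By the Jacobi-Trudi formula this determinant is $\pm s_{i\times(m-i)}(\bar I)$. Now apply Theorem \ref{thm:generation}.
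\end{proof}

Thus $L_I$ is the monotone torus when no $s_{i\times j}(I)$ with $i\le k$ and $j\le n-k$ vanishes. This agrees with Castronovo's criterion \cite{Cas}.

\begin{example}
Let $k=2$ and $I=\{\zeta_1,\zeta_2\}$, and let $\delta$ be the order of $\zeta_1/\zeta_2$. Then $s_{1\times(m-1)}(I)=0$ exactly when $\delta$ divides $m$, while $s_{2\times j}(I)$ never vanishes. So the two largest eigenvalues of $\xi^{(m)}$ coincide on $L_I$ exactly when $\delta$ divides $m$. By \cite{CKO},
\[
L_I\cong(S^3)^{n/\delta-1}\times T^{2n-1-3n/\delta}.
\]
The generating fibers of $\Gr(2,\C^n)$ are therefore indexed by the divisors $\delta>1$ of $n$. For $n=6$, the two non-torus ones are the fibers which \cite{HKL} replaces by immersed Lagrangians.
\end{example}

\begin{example}
Let $\kk$ have characteristic $p$, and let $n$ be a power of $p$. Then $x^n\pm1$ has only one root, so $QH(\Gr(k,\C^n))$ is local. By Theorem \ref{thm:generation}, a single brane split-generates the whole Fukaya category. For $p=2$ and $n=2k$ we have $A_e=1+x^k$, and the fiber is $\U(k)$. This special case is due to Evans-Lekili \cite{EL}.
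\end{example}

\end{document}
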